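\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amstext,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\sm}{\setminus}
\newcommand{\ic}{\mathbf{ic}}
\newcommand{\mfi}{\mathbf{mfi}}
\newcommand{\opt}{\mathbf{opt}}
\newcommand{\gap}{\mathbf{gap}}

\title{An $\cO(\sqrt{\log n})$-Approximation Algorithm for\\ Interval Completion and Linear Arrangement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textsc{Interval Completion} problem asks for the smallest number of edges whose addition turns a graph into an interval graph. We show that it is a special case of \textsc{Min 2CNF Deletion}, through a reduction that preserves the optimum exactly. This gives a randomized polynomial-time $\cO(\sqrt{\log n})$-approximation for the number of \emph{added} edges. Earlier polylogarithmic guarantees applied only to the total number of edges. The same technique gives ratio $\cO(\sqrt{\log n})$ for \textsc{Minimum Linear Arrangement} and \textsc{Storage-Time Product}, improving the ratio $\cO(\sqrt{\log n}\log\log n)$ that has stood for twenty years. For \textsc{Minimum Fill-in} we obtain ratio $\cO(\sqrt{\log n})$ on AT-free graphs and ratio $2$ on cocomparability graphs. All these results come from one lemma: when a submodular function is summed over the prefixes of an ordering, the requirement that the ordering be transitive can be dropped without changing the optimum.
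\end{abstract}

\section{Introduction}
A graph is an \emph{interval graph} if its vertices can be assigned closed intervals of the real line so that two vertices are adjacent exactly when their intervals meet. We study the following problem.

\begin{center}
\fbox{\begin{minipage}{11.5cm}
\noindent\textsc{Interval Completion}\\
{\sl Input:} A graph $G=(V,E)$.\\
{\sl Task:} Find a smallest set $F$ of non-edges such that $(V,E\cup F)$ is an interval graph.
\end{minipage}}
\end{center}

Asking for a chordal graph instead gives \textsc{Minimum Fill-in}. Both problems model the storage needed to factor a sparse symmetric matrix. \textsc{Minimum Fill-in} counts the zeros that become nonzero during elimination, and \textsc{Interval Completion} counts the zeros inside the envelope, or profile, of the reordered matrix. Both are NP-hard \cite{GJ,Yan}.

Much is known about exact algorithms parameterized by the number $k$ of added edges. Fomin and Villanger \cite{FV} solved \textsc{Minimum Fill-in} in time $2^{\cO(\sqrt k\log k)}n^{\cO(1)}$ and asked for a subexponential algorithm for \textsc{Interval Completion}, which had been shown fixed parameter tractable in \cite{VHPT}. Such an algorithm was found by Bliznets et al.\ \cite{BFPP}, and a polynomial kernel was recently announced by Sheng, Bai, and Xiao \cite{SBX}.

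Approximating $k$ has been more difficult. For \textsc{Minimum Fill-in}, Natanzon, Shamir, and Sharan \cite{NSS} find a triangulation with at most $8k^2$ added edges. For \textsc{Interval Completion} we know of no earlier algorithm with a subpolynomial ratio. The approximation literature has instead studied the \emph{total} size $|E|+|F|$, together with two other ordering problems, \textsc{Minimum Linear Arrangement} and \textsc{Storage-Time Product}. Following Ravi, Agrawal, and Klein \cite{RAK}, the ratio for these problems was lowered to $\cO(\log n\log\log n)$ by Even et al.\ \cite{ENRS} and to $\cO(\log n)$ by Rao and Richa \cite{RR}. Charikar, Hajiaghayi, Karloff, and Rao \cite{CHKR} then obtained $\cO(\sqrt{\log n}\log\log n)$, as did Feige and Lee \cite{FL} for linear arrangement. This is still the best known ratio; see Bonnet \cite{Bon}, who also proves hardness results. Constant ratios for linear arrangement and interval completion are ruled out by the Small Set Expansion Hypothesis \cite{RST,WAPL}. Note that a guarantee on $|E|+|F|$ says little about $|F|$ when the graph has many more than $k$ edges.

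We give an $\cO(\sqrt{\log n})$-approximation for $|F|$ itself. This also improves the best ratio for $|E|+|F|$. The same method removes the factor $\log\log n$ for \textsc{Minimum Linear Arrangement} and \textsc{Storage-Time Product}, so that all three problems now match the ratio of Arora, Rao, and Vazirani \cite{ARV} for sparsest cut.

\medskip\noindent\textbf{General overview of our approach.}
An ordering can be described by one Boolean variable for each pair of vertices. In these variables the objectives above can be written with clauses of two literals. The obstacle is transitivity, which needs clauses of three literals, and for such clauses no useful approximation is available in general. We omit transitivity and restore it afterwards at no cost. The algorithm has three steps.

\begin{itemize}
\item[Step A.] Write a 2-CNF formula whose assignments say, for as many non-edges as possible, which of the two intervals is on the left. Only conflicts between two such statements are forbidden.
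\item[Step B.] Find a nearly optimal assignment with the algorithm of Agarwal, Charikar, Makarychev, and Makarychev \cite{ACMM}, and read a tournament from it. This tournament may have many directed cycles.
\item[Step C.] Sort the tournament by repeated pivoting. The average change of the cost over all pivots is a sum of submodular inequalities, so some pivot does not increase the cost.
\end{itemize}

Step~C has two predecessors. Ailon, Charikar, and Newman \cite{ACN} introduced pivoting on tournaments for ranking problems, and Ailon and Mohri \cite{AM10} showed that it preserves certain ranking losses in expectation. Closest to our work is the theorem of Amb\"uhl and Mastrolilli \cite{AM09}, which builds on Correa and Schulz \cite{CS}. It says that transitivity can be dropped from the formulation of precedence-constrained scheduling on one machine, and its proof also averages over the choice of a job. Our Lemma~\ref{lem:pivot} is a statement of this kind for all submodular functions, including cut functions, which are not monotone. Ordering problems with submodular costs were studied by Iwata, Tetali, and Tripathi \cite{ITT}. To our knowledge, neither the lemma nor the reductions to \textsc{Min 2CNF Deletion} have appeared before.

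\medskip
For \textsc{Minimum Fill-in} we obtain ratio $\cO(\sqrt{\log n})$ on AT-free graphs. On cocomparability graphs, where the problem is already NP-hard \cite{Yan}, we show that it is a vertex cover problem and obtain ratio $2$. We do not obtain a polylogarithmic ratio for \textsc{Minimum Fill-in} on all graphs.

Section~\ref{sec:prelim} fixes notation and states the results we use, including the one needed for Step~B. Section~\ref{sec:conflicts} describes Step~A and the passage to tournaments, and Section~\ref{sec:pivot} describes Step~C. The main theorem is proved in Section~\ref{sec:together}. Section~\ref{sec:other} treats linear arrangement, fill-in and related problems, and Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}
Graphs are finite and simple. For $G=(V,E)$ we write $n=|V|$, and $\overline m$ is the number of non-edges. The closed neighborhood of a vertex $v$ is $N[v]$, and $N[X]=\bigcup_{v\in X}N[v]$ for $X\subseteq V$. We denote the optima of \textsc{Interval Completion} and \textsc{Minimum Fill-in} by $\ic(G)$ and $\mfi(G)$. Interval graphs are chordal, so $\mfi(G)\le\ic(G)$.

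\medskip\noindent\textbf{Tournaments and orderings.}
A \emph{tournament} $T$ on $V$ chooses exactly one of $u\to v$ and $v\to u$ for each pair of distinct vertices. We put
\[
P_T(v)=\{u: u\to v\},\qquad P_T[v]=P_T(v)\cup\{v\}.
\]
An \emph{ordering} is a bijection $\sigma\colon V\to\{1,\dots,n\}$. We identify it with the tournament in which $u\to v$ when $\sigma(u)<\sigma(v)$. Then $P_\sigma[v]$ is the prefix that ends with $v$.

\medskip\noindent\textbf{Submodular functions.}
A function $f\colon 2^V\to\mathbb Q$ is \emph{submodular} if
\[
f(X\cap Y)+f(X\cup Y)\le f(X)+f(Y)\qquad\text{for all }X,Y\subseteq V.
\]
For a fixed set $e\subseteq V$, the indicator of $e\cap X\ne\emptyset$ and the indicator of $e\sm X\neq\emptyset$ are submodular functions of $X$, and so are nonnegative combinations of such indicators. In particular, $X\mapsto|N[X]|$ is submodular.

\medskip\noindent\textbf{Min 2CNF Deletion.}
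This problem, also called \textsc{Almost 2-SAT}, asks for an assignment that falsifies as few clauses of a 2-CNF formula as possible. All guarantees for randomized algorithms below hold with probability at least $1/2$, which can be increased by repetition.

\begin{proposition}[\cite{ACMM}]\label{pr:acmm}
\textsc{Min 2CNF Deletion} on formulas with $N$ variables has a randomized polynomial-time $\cO(\sqrt{\log N})$-approximation algorithm.
\end{proposition}

We need a weighted version. In a \emph{weighted formula} each clause has at most two literals and is either \emph{hard}, or \emph{soft} with a nonnegative rational weight. An assignment is \emph{feasible} if it satisfies all hard clauses. Its \emph{cost} is the total weight of the soft clauses it falsifies, and $\opt$ is the least cost of a feasible assignment. The following scaling argument is standard.

\begin{lemma}\label{lem:weights}
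Given a weighted formula with $s\geq 2$ clauses that has a feasible assignment, one can find a feasible assignment of cost $\cO(\sqrt{\log s})\cdot\opt$ in randomized polynomial time.
\end{lemma}
\begin{proof}
The case $\opt=0$ is an instance of 2-SAT, and formulas of bounded size are solved by exhaustive search. Otherwise let $W$ be the largest weight of a clause falsified by a fixed optimal assignment, so that $W\le\opt\le sW$. We try all clause weights as $W$ and keep the best feasible result.

Take $s^3$ copies of each hard clause and $\min\{s^3,\lfloor ws/W\rfloor\}$ copies of each soft clause of weight $w$. To make the copies distinct, write a copy of $\ell\vee\ell'$ as the two clauses $\ell\vee y$ and $\neg y\vee\ell'$ with a new variable $y$. Both can be satisfied if $\ell\vee\ell'$ is true. If it is false, exactly one of them is false.

The resulting unweighted formula has $\cO(s^4)$ variables and optimum at most $\opt\cdot s/W\le s^2$. Proposition~\ref{pr:acmm} approximates it within a factor $\alpha=\cO(\sqrt{\log s})$, and $\alpha<s$ for large $s$. The assignment found therefore falsifies no clause that has $s^3$ copies. So it is feasible, and its cost is at most
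\[
\frac Ws\Big(\alpha\cdot\opt\cdot\frac sW+s\Big)\le(\alpha+1)\,\opt .\qedhere
\]
\end{proof}

\medskip\noindent\textbf{AT-free and cocomparability graphs.}
An \emph{asteroidal triple} consists of three pairwise nonadjacent vertices, every two of which are joined by a path that avoids the closed neighborhood of the third. A graph without such a triple is \emph{AT-free}. A \emph{minimal triangulation} of $G$ is a chordal supergraph on $V$ whose set of added edges is inclusion-minimal.

\begin{proposition}[\cite{Moh}]\label{pr:atfree}
Every minimal triangulation of an AT-free graph is an interval graph.
\end{proposition}

A graph is a \emph{cocomparability graph} if there is a partial order on its vertices in which two distinct vertices are comparable exactly when they are nonadjacent. Such an order can be computed in polynomial time \cite{Gol}.

\section{Conflicts}\label{sec:conflicts}
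A \emph{separated pair} of $G$ is an ordered pair $(a,b)$ of distinct nonadjacent vertices. We read it as the statement that the interval of $a$ lies to the left of the interval of $b$. Two separated pairs $(a,b)$ and $(c,d)$ are \emph{in conflict} if
\[
d\in N[a]\quad\text{and}\quad b\in N[c].
\]
The neighborhoods are closed, so $(a,b)$ is in conflict with $(b,a)$. A set $R$ of separated pairs is \emph{conflict-free} if no two of its members are in conflict. Such a set contains at most one pair for each non-edge.

Conflicts include the two classical obstructions in the characterization of interval graphs by Gilmore and Hoffman \cite{GH}. The diagonals of an induced $4$-cycle are always in conflict. The conflicts with $a=d$ or $b=c$ are the forcing rule for transitive orientations of the complement.

\begin{lemma}\label{lem:lower}
Every graph $G$ has a conflict-free set of size $\overline m-\ic(G)$.
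\end{lemma}
\begin{proof}
Let $[l(v),r(v)]$, $v\in V$, be intervals representing an optimal interval supergraph $H$, and let $R=\{(a,b): r(a)<l(b)\}$. Each non-edge of $H$ contributes exactly one pair, so $|R|=\overline m-\ic(G)$. If $(a,b),(c,d)\in R$ were in conflict, then the interval of $b$ would meet that of $c$, and the interval of $d$ would meet that of $a$. This gives the contradiction
\[
r(a)<l(b)\le r(c)<l(d)\le r(a).\qedhere
\]
\end{proof}

A conflict-free set need not come from any family of intervals. For example, in an edgeless graph the arcs of every tournament are conflict-free. To compare conflict-free sets with interval supergraphs, we define for a tournament $T$ on $V$
\[
\Psi(T)=\sum_{v\in V}\big|N[P_T[v]]\big| .
\]

\begin{lemma}\label{lem:tournament}
Given a conflict-free set $R$, one can construct in polynomial time a tournament $T$ with $\Psi(T)\le n^2-|R|$.
\end{lemma}
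\begin{proof}
Put $R(v)=\{b:(v,b)\in R\}$. For distinct vertices $u$ and $v$, at least one of the sets $N[u]\cap R(v)$ and $N[v]\cap R(u)$ is empty. Indeed, if $b$ is in the first and $d$ is in the second, then $(v,b)$ and $(u,d)$ are in conflict.

We can therefore orient every pair of vertices so that $u\to v$ implies $N[u]\cap R(v)=\emptyset$. We also have $N[v]\cap R(v)=\emptyset$. Hence $N[P_T[v]]$ is disjoint from $R(v)$ and has at most $n-|R(v)|$ vertices. Summing over $v$ proves the lemma.
\end{proof}

For an ordering, $\Psi$ measures the profile. We include the short proof of the direction that we need.

\begin{lemma}\label{lem:profile}
Given an ordering $\sigma$, one can construct in polynomial time an interval supergraph of $G$ with at least $n^2-\Psi(\sigma)$ non-edges.
\end{lemma}
\begin{proof}
Assign to $v$ the interval $[l(v),\sigma(v)]$, where $l(v)=\min\{\sigma(u):u\in N[v]\}$, and let $H$ be the intersection graph. If $uv\in E$ and $\sigma(u)<\sigma(v)$, then both intervals contain $\sigma(u)$. Thus $H$ is a supergraph of $G$.

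There are exactly $n^2-\Psi(\sigma)$ ordered pairs $(v,b)$ with $b\notin N[P_\sigma[v]]$. For each of them $l(b)>\sigma(v)$, so the interval of $v$ lies strictly to the left of the interval of $b$. These pairs give distinct non-edges of $H$.
\end{proof}

\section{From tournaments to orderings}\label{sec:pivot}
It remains to turn the tournament of Lemma~\ref{lem:tournament} into an ordering without increasing $\Psi$. We prove this for a more general cost, which is needed in Section~\ref{sec:other}. Let $f,g\colon2^V\to\mathbb Q$ be submodular, let $p\colon V\to\mathbb Q_{>0}$, and define
\[
\Phi(T)=\sum_{v\in V}p(v)\,\Big(f(P_T[v])+g(P_T(v))\Big).
\]

\begin{lemma}\label{lem:pivot}
Given a tournament $T$, one can compute an ordering $\sigma$ with $\Phi(\sigma)\le\Phi(T)$ in polynomial time, using $\cO(n^3)$ evaluations of $f$ and $g$. Moreover, every set $P_\sigma[v]$ is obtained from the sets $P_T[u]$, $u\in V$, by unions and intersections.
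\end{lemma}
\begin{proof}
We maintain a tournament $S$ and an ordered partition of $V$ into blocks. The invariant is that every arc of $S$ between two different blocks goes from the earlier block to the later one. Initially $S=T$ and $V$ is the only block. When all blocks are singletons, $S$ is an ordering and we stop. We write $P(v)$ and $P[v]$ for $P_S(v)$ and $P_S[v]$.

Let $B$ be a block with at least two vertices, and let $Q$ be the union of the blocks before it. By the invariant, $Q\subseteq P(v)\subseteq Q\cup B$ for all $v\in B$. For a \emph{pivot} $a\in B$ put
\[
B^-=\{v\in B: v\to a\},\qquad B^+=\{v\in B: a\to v\}.
\]
Let $S^a$ be obtained from $S$ by directing all arcs between $B^-$ and $B^+$ from $B^-$ to $B^+$. Then $S^a$ satisfies the invariant for the partition in which $B$ is replaced by the nonempty sets among $B^-,\{a\},B^+$, in this order.

We determine how the sets $P(v)$ change. Note that $P(a)=Q\cup B^-$.
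\begin{itemize}
\item If $v\in B^-$, then $P(v)$ loses its vertices in $B^+$. Since $a\notin P[v]$,
\begin{equation}\label{eq:cap}
P_{S^a}(v)=P(v)\cap P(a),\qquad P_{S^a}[v]=P[v]\cap P[a].
\end{equation}
\item If $v\in B^+$, then $P(v)$ gains all of $B^-$. Since $Q\cup\{a\}\subseteq P(v)$,
\begin{equation}\label{eq:cup}
P_{S^a}(v)=P(v)\cup P(a),\qquad P_{S^a}[v]=P[v]\cup P[a].
\end{equation}
\item If $v=a$ or $v\notin B$, then $P(v)$ does not change.
\end{itemize}

Now consider the sum
\[
\Delta=\sum_{a\in B}p(a)\big(\Phi(S^a)-\Phi(S)\big).
\]
It has one term for each pivot $a\in B$ and each other vertex of $B$. We group these terms by the arcs $u\to v$ of $S$ inside $B$. When $v$ is the pivot, the sets of $u$ are replaced by the intersections in \eqref{eq:cap}. When $u$ is the pivot, the sets of $v$ are replaced by the unions in \eqref{eq:cup}. Both terms have the coefficient $p(u)p(v)$. So the arc contributes to $\Delta$ exactly $p(u)p(v)$ times
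\begin{align*}
&f(P[u]\cap P[v])+f(P[u]\cup P[v])-f(P[u])-f(P[v])\\
+\;&g(P(u)\cap P(v))+g(P(u)\cup P(v))-g(P(u))-g(P(v)).
\end{align*}
Both lines are nonpositive by submodularity. Hence $\Delta\le0$, and some pivot $a\in B$ satisfies $\Phi(S^a)\le\Phi(S)$.

We find such a pivot with $\cO(n^2)$ evaluations, replace $S$ by $S^a$, and refine the partition. Each step increases the number of blocks, so there are at most $n-1$ steps. The last statement of the lemma follows from \eqref{eq:cap} and \eqref{eq:cup} by induction.
\end{proof}

\section{Putting things together}\label{sec:together}
We first show that conflict-free sets describe \textsc{Interval Completion} exactly.

\begin{theorem}\label{thm:exact}
Given a graph $G$ and a conflict-free set $R$, one can construct in polynomial time an interval supergraph of $G$ with at most $\overline m-|R|$ added edges. Consequently,
\[
\ic(G)=\overline m-\max\{|R|: R\text{ is conflict-free}\}.
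\]
\end{theorem}
\begin{proof}
Lemma~\ref{lem:tournament} gives a tournament $T$ with $\Psi(T)\le n^2-|R|$. Apply Lemma~\ref{lem:pivot} with $f(X)=|N[X]|$, $g=0$ and $p=1$, so that $\Phi=\Psi$. We obtain an ordering $\sigma$ with $\Psi(\sigma)\le n^2-|R|$. By Lemma~\ref{lem:profile}, it yields an interval supergraph that keeps at least $|R|$ of the $\overline m$ non-edges of $G$. Together with Lemma~\ref{lem:lower}, this also proves the formula for $\ic(G)$.
\end{proof}

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, given an $n$-vertex graph $G$, finds an interval supergraph of $G$ with $\cO(\sqrt{\log n})\cdot\ic(G)$ added edges.
\end{theorem}
\begin{proof}
We may assume that $G$ is not complete.

\smallskip\noindent\textbf{Step A.}
Introduce a variable $z_{ab}$ for each separated pair $(a,b)$. For every two pairs $(a,b)$ and $(c,d)$ in conflict, add the hard clause $\neg z_{ab}\vee\neg z_{cd}$. For every non-edge $ab$, add the soft clause $z_{ab}\vee z_{ba}$ of weight $1$. There are $\cO(n^4)$ clauses. Feasible assignments correspond to conflict-free sets $R$. Since $R$ contains at most one pair for each non-edge, the cost of the assignment is $\overline m-|R|$. By Theorem~\ref{thm:exact}, the optimum of the formula is $\ic(G)$.

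\smallskip\noindent\textbf{Step B.}
By Lemma~\ref{lem:weights}, we find a conflict-free set $R$ with $\overline m-|R|\le\cO(\sqrt{\log n})\cdot\ic(G)$.

\smallskip\noindent\textbf{Step C.}
By Theorem~\ref{thm:exact}, we turn $R$ into an interval supergraph with at most $\overline m-|R|$ added edges.
\end{proof}

Theorem~\ref{thm:exact} also transfers parameterized results. In the graph whose vertices are the separated pairs and whose edges are the conflicts, the edges between $(a,b)$ and $(b,a)$ form a perfect matching of size $\overline m$. The minimum vertex cover of this graph has size exactly $\overline m+\ic(G)$. So \textsc{Interval Completion} is a special case of \textsc{Vertex Cover} above maximum matching, with the same parameter. The algorithm of \cite{LNRRS} and the randomized kernel of \cite{KW} for that problem thus give short new proofs that \textsc{Interval Completion} is fixed parameter tractable and has a randomized polynomial compression.

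\section{Applications to other problems}\label{sec:other}

\noindent\textbf{Minimum Linear Arrangement and related problems.}
We treat several problems at once through a common generalization.

\begin{center}
\fbox{\begin{minipage}{11.5cm}
\noindent\textsc{Gap Arrangement}\\
{\sl Input:} A set $V$ with weights $p(v)>0$, a family $\mathcal E$ of nonempty subsets of $V$ with weights $w(e)\ge0$, and an acyclic digraph $D$ on $V$.\\
{\sl Task:} Find a topological ordering $\sigma$ of $D$ minimizing the sum of $w(e)p(a)$ over all $e\in\mathcal E$ and all $a\in V\sm e$ that lie between two elements of $e$.
\end{minipage}}
\end{center}

\begin{theorem}\label{thm:gap}
\textsc{Gap Arrangement} has a randomized polynomial-time approximation algorithm with ratio $\cO(\sqrt{\log(|V|+|\mathcal E|)})$.
\end{theorem}
\begin{proof}
In a tournament $T$, say that $a$ \emph{splits} $e$ if $a\notin e$ and $e$ meets both $P_T(a)$ and $V\sm P_T[a]$. Let $\gap(T)$ be the sum of $w(e)p(a)$ over all pairs such that $a$ splits $e$. For an ordering, this is the objective of the problem. Call $T$ \emph{admissible} if every set $P_T[a]$ is closed under taking predecessors in $D$. An ordering is admissible exactly when it is a topological ordering of $D$.

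\smallskip\noindent\textbf{Step A.}
Introduce one variable for each pair of elements of $V$. Let $x_{ua}$ be the literal stating that $u\to a$, so that $x_{au}=\neg x_{ua}$. Assignments of these variables are exactly the tournaments on $V$. For each arc $(u,v)$ of $D$, add the hard clause $x_{uv}$ and the hard clauses $\neg x_{va}\vee x_{ua}$ for all $a\notin\{u,v\}$. These clauses say precisely that the tournament is admissible.

For each $e\in\mathcal E$ and $a\notin e$, introduce variables $l_{ea}$ and $r_{ea}$. Add the hard clauses
\[
\neg x_{ua}\vee l_{ea}\qquad\text{and}\qquad x_{ua}\vee r_{ea}\qquad(u\in e),
\]
and the soft clause $\neg l_{ea}\vee\neg r_{ea}$ of weight $w(e)p(a)$. The hard clauses force both $l_{ea}$ and $r_{ea}$ to be true exactly when $a$ splits $e$. So the cheapest feasible assignment extending an admissible tournament $T$ has cost $\gap(T)$. In particular, the optimum of the formula is at most the optimum of the instance.

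\smallskip\noindent\textbf{Step B.}
The number of clauses is polynomial in $|V|+|\mathcal E|$. By Lemma~\ref{lem:weights}, we find an admissible tournament $T$ for which $\gap(T)$ is within the claimed factor of the optimum.

\smallskip\noindent\textbf{Step C.}
Consider the submodular functions
\[
f(X)=\sum_{e:\,e\cap X\ne\emptyset}w(e),\qquad g(X)=\sum_{e:\,e\sm X\ne\emptyset}w(e).
\]
Fix any tournament $S$, an element $a$ and a set $e$. We count how often $w(e)$ occurs in $f(P_S[a])+g(P_S(a))$. If $a\in e$, it occurs twice. If $a\notin e$, it occurs twice when $a$ splits $e$ and once otherwise, because $e$ is nonempty. Therefore
\[
\Phi(S)=\gap(S)+\sum_{e\in\mathcal E}w(e)\Big(\sum_{a\in V}p(a)+\sum_{a\in e}p(a)\Big),
\]
and the second term does not depend on $S$. Lemma~\ref{lem:pivot} thus gives an ordering $\sigma$ with $\gap(\sigma)\le\gap(T)$. Unions and intersections of sets closed under predecessors are again closed under predecessors. By the last statement of that lemma, $\sigma$ is admissible.
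\end{proof}

In \textsc{Minimum Linear Arrangement} we are given a graph with edge weights $w\geq 0$ and seek an ordering minimizing $\sum_{uv\in E}w(uv)\,|\sigma(u)-\sigma(v)|$. In \textsc{Storage-Time Product} we are given an acyclic digraph with execution times $p(v)>0$ and storage requirements $w(u,v)\geq0$. We seek a topological ordering minimizing
\[
\sum_{(u,v)}w(u,v)\sum_{a:\ \sigma(u)\le\sigma(a)\le\sigma(v)}p(a).
\]
In \textsc{Consecutive Ones Augmentation} we must change as few zeros of a binary matrix to ones as possible, so that for some order of the columns the ones of each row are consecutive.

\begin{theorem}\label{thm:mla}
\textsc{Minimum Linear Arrangement} and \textsc{Storage-Time Product} on $n$ vertices, and \textsc{Consecutive Ones Augmentation} on matrices with $n$ entries, have randomized polynomial-time $\cO(\sqrt{\log n})$-approximation algorithms.
\end{theorem}
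\begin{proof}
For linear arrangement take $\mathcal E=E$, $p=1$, and $D$ without arcs. The objective equals $\gap(\sigma)+\sum_{e}w(e)$. For storage-time product let $D$ be the given digraph and let $\mathcal E$ consist of the pairs joined by its arcs. The objective equals $\gap(\sigma)+\sum_{(u,v)}w(u,v)(p(u)+p(v))$. In both cases the second term is a nonnegative constant, so the ratio of Theorem~\ref{thm:gap} carries over.

For the third problem let $V$ be the set of columns and let $\mathcal E$ consist of the supports of the nonzero rows, each weighted by its multiplicity. Take $p=1$ and $D$ without arcs. The number of zeros that must be changed for the column order $\sigma$ is $\gap(\sigma)$.
\end{proof}

For linear arrangement the proof gives more: the ratio applies to the excess of the cost over the trivial lower bound $\sum_e w(e)$.

\medskip\noindent\textbf{Minimum Fill-in.}
Let $C(G)$ be the graph whose vertices are the non-edges of $G$, two of them being adjacent when they are the diagonals of an induced $4$-cycle of $G$.

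\begin{theorem}\label{thm:fill}
On AT-free graphs, \textsc{Minimum Fill-in} has a randomized polynomial-time $\cO(\sqrt{\log n})$-approximation algorithm. If $G$ is a cocomparability graph, then $\mfi(G)$ equals the vertex cover number of $C(G)$, and a triangulation with at most $2\,\mfi(G)$ added edges can be found in deterministic polynomial time.
\end{theorem}
\begin{proof}
If $G$ is AT-free, then $\mfi(G)=\ic(G)$ by Proposition~\ref{pr:atfree}. The interval supergraph of Theorem~\ref{thm:main} is chordal, which proves the first statement.

Let $G$ be a cocomparability graph with partial order $<$. The added edges of any triangulation form a vertex cover of $C(G)$. Conversely, let $F$ be a vertex cover of $C(G)$ and put
\[
R=\{(a,b): a<b,\ ab\notin F\}.
\]
Suppose that $(a,b),(c,d)\in R$ are in conflict. Then neither $a<d$ nor $c<b$ holds. Each of $a\le c$ and $b\le d$ would imply $a<d$, and each of $c\le a$ and $d\le b$ would imply $c<b$. Hence $ac$ and $bd$ are edges of $G$. It follows that $a\ne d$ and $b\ne c$, since $cd$ is a non-edge. So $ad$ and $bc$ are edges too. Thus $ab$ and $cd$ are the diagonals of an induced $4$-cycle and neither is in $F$, a contradiction.

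Therefore $R$ is conflict-free, and $|R|=\overline m-|F|$. Theorem~\ref{thm:exact} gives a chordal supergraph with at most $|F|$ added edges. Taking $F$ to be a minimum vertex cover proves the equality. Taking the vertices of a maximal matching of $C(G)$ gives the algorithm.
\end{proof}

By the observation of Yannakakis \cite{Yan}, \textsc{Minimum Chain Completion} is \textsc{Minimum Fill-in} on complements of bipartite graphs. These are cocomparability graphs, so the ratio $2$ applies to it as well. This special case is essentially the bipartite case of the scheduling theorem in \cite{AM09}, and we do not claim it as new.

\section{Conclusions and open problems}\label{sec:conclusion}
We have shown that \textsc{Interval Completion}, \textsc{Minimum Linear Arrangement} and \textsc{Storage-Time Product} reduce to \textsc{Min 2CNF Deletion} with no loss in the optimum. They inherit its ratio $\cO(\sqrt{\log n})$, and up to a constant factor they will inherit any future polylogarithmic improvement of that ratio.

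The main question left open is whether \textsc{Minimum Fill-in} has a polylogarithmic approximation on all graphs. Two disjoint intervals can be placed in only two ways, which is why our soft clauses have two literals. In an elimination tree, two nonadjacent vertices may also be incomparable, and we do not know how to express this third possibility in 2-CNF.

Lemma~\ref{lem:pivot} concerns sums over prefixes. Can a related argument give ratio $\cO(\sqrt{\log n})$ for \textsc{Pathwidth} or \textsc{Cutwidth}, where the maximum over prefixes is minimized? Finally, is there a polylogarithmic approximation for the number of added edges in \textsc{Proper Interval Completion}?

\begin{small}
\begin{thebibliography}{99}

\bibitem{ACMM} A.~Agarwal, M.~Charikar, K.~Makarychev, and Y.~Makarychev. $O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min 2CNF Deletion, and directed cut problems. In \emph{STOC}, 2005.

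\bibitem{ACN} N.~Ailon, M.~Charikar, and A.~Newman. Aggregating inconsistent information: ranking and clustering. \emph{J. ACM} 55, 2008.

\bibitem{AM10} N.~Ailon and M.~Mohri. Preference-based learning to rank. \emph{Machine Learning} 80, 2010.

\bibitem{AM09} C.~Amb\"uhl and M.~Mastrolilli. Single machine precedence constrained scheduling is a vertex cover problem. \emph{Algorithmica} 53, 2009.

\bibitem{ARV} S.~Arora, S.~Rao, and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM} 56, 2009.

\bibitem{BFPP} I.~Bliznets, F.~V. Fomin, M.~Pilipczuk, and M.~Pilipczuk. Subexponential parameterized algorithm for Interval Completion. \emph{ACM Trans. Algorithms} 14, 2018.

\bibitem{Bon} \'E.~Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558, 2026.

\bibitem{CHKR} M.~Charikar, M.~T. Hajiaghayi, H.~Karloff, and S.~Rao. $\ell_2^2$ spreading metrics for vertex ordering problems. \emph{Algorithmica} 56, 2010. Preliminary version in \emph{SODA}, 2006.

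\bibitem{CS} J.~R. Correa and A.~S. Schulz. Single-machine scheduling with precedence constraints. \emph{Math. Oper. Res.} 30, 2005.

\bibitem{ENRS} G.~Even, J.~Naor, S.~Rao, and B.~Schieber. Divide-and-conquer approximation algorithms via spreading metrics. \emph{J. ACM} 47, 2000.

\bibitem{FL} U.~Feige and J.~R. Lee. An improved approximation ratio for the minimum linear arrangement problem. \emph{Inform. Process. Lett.} 101, 2007.

\bibitem{FV} F.~V. Fomin and Y.~Villanger. Subexponential parameterized algorithm for Minimum Fill-in. \emph{SIAM J. Comput.} 42, 2013. arXiv:1104.2230.

\bibitem{GJ} M.~R. Garey and D.~S. Johnson. \emph{Computers and Intractability}. Freeman, 1979.

\bibitem{GH} P.~C. Gilmore and A.~J. Hoffman. A characterization of comparability graphs and of interval graphs. \emph{Canad. J. Math.} 16, 1964.

\bibitem{Gol} M.~C. Golumbic. \emph{Algorithmic Graph Theory and Perfect Graphs}. Academic Press, 1980.

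\bibitem{ITT} S.~Iwata, P.~Tetali, and P.~Tripathi. Approximating minimum linear ordering problems. In \emph{APPROX}, 2012.

\bibitem{KW} S.~Kratsch and M.~Wahlstr\"om. Representative sets and irrelevant vertices: new tools for kernelization. \emph{J. ACM} 67, 2020.

\bibitem{LNRRS} D.~Lokshtanov, N.~S. Narayanaswamy, V.~Raman, M.~S. Ramanujan, and S.~Saurabh. Faster parameterized algorithms using linear programming. \emph{ACM Trans. Algorithms} 11, 2014.

\bibitem{Moh} R.~H. M\"ohring. Triangulating graphs without asteroidal triples. \emph{Discrete Appl. Math.} 64, 1996.

\bibitem{NSS} A.~Natanzon, R.~Shamir, and R.~Sharan. A polynomial approximation algorithm for the minimum fill-in problem. \emph{SIAM J. Comput.} 30, 2000.

\bibitem{RST} P.~Raghavendra, D.~Steurer, and M.~Tulsiani. Reductions between expansion problems. In \emph{CCC}, 2012.

\bibitem{RR} S.~Rao and A.~W. Richa. New approximation techniques for some linear ordering problems. \emph{SIAM J. Comput.} 34, 2004.

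\bibitem{RAK} R.~Ravi, A.~Agrawal, and P.~Klein. Ordering problems approximated: single-processor scheduling and interval graph completion. In \emph{ICALP}, 1991.

\bibitem{SBX} Z.~Sheng, T.~Bai, and M.~Xiao. Polynomial kernels for Interval Completion. arXiv:2610.10319, 2026.

\bibitem{VHPT} Y.~Villanger, P.~Heggernes, C.~Paul, and J.~A. Telle. Interval completion is fixed parameter tractable. \emph{SIAM J. Comput.} 38, 2009.

\bibitem{WAPL} Y.~Wu, P.~Austrin, T.~Pitassi, and D.~Liu. Inapproximability of treewidth and related problems. \emph{J. Artif. Intell. Res.} 49, 2014.

\bibitem{Yan} M.~Yannakakis. Computing the minimum fill-in is NP-complete. \emph{SIAM J. Algebraic Discrete Methods} 2, 1981.

\end{thebibliography}
\end{small}

\end{document}
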